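# Constant-Quality Tree Sparsifiers for Graphs Excluding a Series-Parallel Minor

Claude

*Autonomous unpublished manuscript*

## Abstract

A *tree cut-sparsifier* of quality $\alpha$ for a capacitated graph $G$ is one tree from which every cut of $G$ can be read off within a factor of $\alpha$. It is a *tree flow-sparsifier* if the same holds for the congestion of every multi-commodity flow problem.

We determine the minor-closed classes on which constant quality is possible. For every series-parallel graph $H$, we give a polynomial-time algorithm that constructs a tree flow-sparsifier, and hence a tree cut-sparsifier, of quality $O_H(1)$ for any $H$-minor-free graph with arbitrary capacities. No other excluded minor suffices, because series-parallel graphs require quality $\Omega(\log n)$. Constant quality was known for outerplanar graphs [Naves, Shepherd, and Xia, IPCO 2021]. Our result extends it to graphs of bounded pathwidth, $k$-outerplanar graphs and $K_{2,t}$-minor-free graphs, among others.

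The proof has two main steps. A *peeling step* combines a tree for a set of terminals with a tree for the rest of the graph. A *marking step* uses the capacities to set aside many complicated subgraphs, and replaces each by a marked edge. Either the marked edges form a larger series-parallel minor, or they lead to a set of terminals that can be peeled.

## 1 Introduction

Let $G=(V,E,c)$ be an undirected graph with edge capacities, and let $n=|V|$. A capacitated tree $T$ whose node set contains $V$ is a *tree cut-sparsifier* of quality $\alpha$ if every $S\subseteq V$ satisfies
$$\operatorname{cap}_G(S,V\setminus S)\le \operatorname{mincut}_T(S,V\setminus S)\le \alpha\cdot\operatorname{cap}_G(S,V\setminus S).$$
Here $\operatorname{mincut}_T(S,V\setminus S)$ is the least capacity of a set of tree edges separating $S$ from $V\setminus S$.

We call $T$ a *tree flow-sparsifier* of quality $\alpha$ if demands routable in $G$ are routable in $T$, and demands on $V$ routable in $T$ are routable in $G$ with congestion $\alpha$. Such a tree is also a cut-sparsifier of quality $\alpha$.

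Räcke [Räc02] showed that every graph has a tree flow-sparsifier of polylogarithmic quality. Harrelson, Hildrum, and Rao [HHR03] obtained quality $O(\log^2 n\log\log n)$ in polynomial time. For cuts, Räcke and Shah [RS14] proved that quality $O(\log n\log\log n)$ exists, and Hajiaghayi [Haj26] recently lowered this to $O(\log n)$. The last bound is tight already on the diamond graphs [HMR25, Haj26], which are series-parallel, that is, $K_4$-minor-free.

Thus neither planarity nor bounded treewidth removes the dependence on $n$. Outerplanarity does: Naves, Shepherd, and Xia [NSX21] found a tree of quality $14$ for every outerplanar graph, and remarked that they knew of no other family with a constant bound. This leaves the question of which minor-closed classes admit constant quality. To our knowledge, it was open even for graphs of bounded pathwidth and for $2$-outerplanar graphs. We answer it in full.

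**Theorem 1.1.** *For every series-parallel graph $H$ there is a constant $\alpha(H)$ such that every capacitated $H$-minor-free graph has a tree flow-sparsifier, and hence a tree cut-sparsifier, of quality $\alpha(H)$. For fixed $H$ and rational capacities, such a tree can be computed in polynomial time.*

A minor-closed class either omits a series-parallel graph or contains all diamond graphs. Combining Theorem 1.1 with the bounds above gives a dichotomy.

**Corollary 1.2.** *A minor-closed class has tree cut-sparsifiers of constant quality for all capacities if and only if it omits a series-parallel graph. The same holds for tree flow-sparsifiers. On every other minor-closed class, the worst-case quality of tree cut-sparsifiers is $\Theta(\log n)$.*

The theorem covers graphs of bounded pathwidth, which omit a tree, and graphs with a bounded feedback vertex set, which omit a union of triangles. It also covers $K_{2,t}$-minor-free graphs and $k$-outerplanar graphs (see Section 1.2). Our constant $\alpha(H)$ is very large, and we do not try to optimize it. Unlike the tree of [NSX21], ours may have additional nodes and need not be a subgraph of $G$.

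### 1.1 Techniques

**Peeling.** Suppose that one tree captures the flows between the vertices of a set $A$, and another captures the flows in $G-A$. We combine them into a tree for $G$ whose quality depends only on the two given qualities. This holds in every graph.

**Marking Cores.** We cut a tree decomposition into regions that are just complicated enough to contain a prescribed minor. A minimum multiway cut in each region gives a connected *core* that contains the minor and can be contracted at constant loss. A tree on a few vertices of the core then carries all of its traffic. The rest of the core is free for building larger minors.

**Cycles and Bonds.** We replace the freed subgraphs by marked edges, and add a root edge. A cycle through the root and two marked edges puts two copies of the minor in series. A bond (a minimal edge cut) through them puts the copies in parallel. If either configuration is missing, we find a set $A$ to peel.

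### 1.2 Further Background

More is known when a distribution over trees is allowed. Outerplanar graphs [GNRS04], $k$-outerplanar graphs [CGN+06, CCE+26] and graphs of bounded pathwidth [LS09] embed into random trees with constant distortion. Diamond graphs do not [GNRS04], so each of these classes omits a diamond. Such embeddings transfer to capacities [Räc08, AF09], but the resulting guarantee holds only on average over the trees.

This is not enough for throughput problems, which motivated the single tree of [NSX21]. For example, consider weighted unit requests in an $H$-minor-free graph with integer capacities. Lower each edge capacity of our tree to the capacity of the cut it induces in $G$, and run the $4$-approximation for trees [CMS07]. The selected requests have at least a quarter of the optimal all-or-nothing weight, and are fractionally routable in $G$ with congestion $\alpha(H)$.

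Our peeling step is a capacity analogue of the peeling lemma of Lee and Sidiropoulos [LS09], from which we take the name. Its clustering has the two guarantees of the refinement phase in [HHR03, RS14, ADK26]: cluster boundaries are well connected inside their clusters, and inter-cluster edges can be routed to the outer boundary. We need these guarantees only on a tree, where they hold with constant loss. Our planar base case follows [NSX21] in removing Steiner points from the dual graph.

### 1.3 Related Work

A separate line of work constructs tree sparsifiers of polylogarithmic quality in almost-linear or near-linear time [RST14, ADK26, HMR25]. Triples of edges that lie in no cycle, or in no bond, were characterized by Watkins and Mesner and by Chakravarti and Robertson; see [Sey86]. Lemma 7.1 is a version of the bond characterization for many edges.

**Recent Work.** Chudnovsky, Codsi, Divoux, Seymour, and Yepremyan [CCD+26] describe the series-parallel graphs, and the $3$-connected graphs of treewidth three, that exclude a series-parallel minor. They also announce a description for general graphs. They work with the same series and parallel doublings as we do, and their outerplanar and dual-outerplanar pieces correspond to our two base cases. Our proof does not use their theorems.

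## 2 Overview of Our Results and Techniques

Section 2.1 introduces the language in which we compare networks. Section 2.2 reduces Theorem 1.1 to a statement about one doubling, and Section 2.3 outlines its proof.

### 2.1 Preliminaries

A *network* is a finite loopless multigraph with non-negative capacities. Edges of capacity zero belong to the underlying graph. A *demand* on a vertex set $A$ is a network on $A$ whose capacities are the amounts to be routed. Disjoint paths are vertex-disjoint.

A *placement* of a set is a map $\varphi$ from it into $(\mathbb R^d,\|\cdot\|_\infty)$, for any $d$. The *energy* of a placement of $V(N)$ is
$$\mathcal E_N(\varphi)=\sum_{uv\in E(N)}c(uv)\,\|\varphi(u)-\varphi(v)\|.$$
If $\varphi$ is defined only on a set $A$ of *terminals*, then $\mathcal E_N(\varphi)$ denotes the minimum over all extensions.

**Definition 2.1 (Equivalence and Goodness).** Networks $N$ and $N'$ are *$\gamma$-equivalent on $A$* if $\gamma^{-1}\mathcal E_N\le\mathcal E_{N'}\le\gamma\,\mathcal E_N$ on all placements of $A$. The pair $(N,A)$ is *$\gamma$-good* if $N$ is $\gamma$-equivalent on $A$ to a tree (equivalently, a forest). A network $N$ is $\gamma$-good if $(N,V(N))$ is. A graph is $\gamma$-good if every network on it is. A class of graphs is *good* if one $\gamma$ serves for all its members.

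When we omit $\gamma$, it is a constant that depends only on the constants and classes in the hypotheses of the statement at hand.

The next fact is linear programming duality for multi-commodity flows (see [Sch03]). It uses that finite metrics embed isometrically into $\ell_\infty$, and that Lipschitz maps into $\ell_\infty$ extend with the same constant.

**Fact 2.2.** *A demand $\Delta$ on $A$ is routable in $N$ with congestion $\gamma$ if and only if $\mathcal E_\Delta\le\gamma\,\mathcal E_N$ on all placements of $A$. Moreover, $\mathcal E_N(\varphi)$ is the maximum of $\mathcal E_\Delta(\varphi)$ over the demands $\Delta$ on $A$ that are routable in $N$.*

Hence two networks are $\gamma$-equivalent on $A$ exactly when each demand on $A$ that is routable in one is routable in the other with congestion $\gamma$. If $N$ is $\gamma$-good, scaling its tree by $\gamma$ gives a tree flow-sparsifier of quality $\gamma^2$.

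### 2.2 Our Contribution

Let $Y$ be a graph with two distinguished ends. Its *series doubling* and *parallel doubling* join two copies of $Y$ in series and in parallel. A graph *contains $Y$ between $x$ and $y$* if it has $Y$ as a minor, with $x$ and $y$ in the branch sets of the first and second ends.

**Definition 2.3 (Rich Graph).** A graph is *$Y$-rich* if it is $2$-connected and contains $Y$ between every two distinct vertices. Let $\mathcal C_w(Y)$ be the class of graphs of treewidth at most $w$ that have no $Y$-rich subgraph.

**Theorem 2.4.** *Let $Y'$ be the series or the parallel doubling of $Y$. If $\mathcal C_w(Y)$ is good, then so is $\mathcal C_w(Y')$.*

*Proof of Theorem 1.1.* Let $Y_0$ be an edge, and obtain $Y_1,Y_2,\dots$ by doubling alternately in series and in parallel. The graphs $Y_{2j}$ are the diamonds. By induction on series and parallel compositions, every series-parallel graph $H$ is a minor of some $Y_j$. Since $H$ is planar, the $H$-minor-free graphs have treewidth at most some $w$ [RS86]. They therefore belong to $\mathcal C_w(Y_j)$.

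The members of $\mathcal C_w(Y_0)$ are forests up to parallel edges, so this class is good. Now apply Theorem 2.4 $j$ times. The running time is treated in Appendix A. ∎

### 2.3 Reducing the Adhesion

We prove Theorem 2.4 by induction on the size of the separators in a decomposition of $G$. The marked regions are spread so densely that a connected subgraph reaching all of them meets every separator between the regions. What remains outside such a subgraph has smaller separators, and is good by induction.

In the parallel case, the connected subgraph is essentially the outer face of a plane graph. In the series case, the marked edges are essentially rungs between two copies of a tree. In both cases we have a tree for suitable terminals, and peeling completes the argument.

Section 3 collects further tools. Section 4 proves the peeling step and the two base cases, and Section 5 proves the marking step. Section 6 turns cores into marked edges and deduces Theorem 2.4 from a statement about such edges, which Section 7 proves.

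## 3 Additional Preliminaries

### 3.1 Basic Operations

**Fact 3.1.**

1. *Let $N$ be a union of edge-disjoint networks $N_i$, and let $A_i\subseteq V(N_i)$ contain all vertices that $N_i$ shares with the others. Replace every $N_i$ by a network that is $\gamma$-equivalent on $A_i$ and has private non-terminals. The result is $\gamma$-equivalent to $N$ on $\bigcup_i A_i$.*
2. *A network is $\gamma$-good if and only if all its blocks are.*
3. *Suppose that $V(N)$ is covered by disjoint trees with one terminal each. Suppose that the tree edges have capacity $\Lambda$ and the other edges have total capacity at most $\Lambda$. Then contracting tree edges preserves the energy of all terminal placements. In particular, minors of a $\gamma$-good graph are $\gamma$-good.*
4. *A network on $b$ vertices, with parallel edges merged, is $b^2$-equivalent to its maximum spanning forest.*
5. *Suppose that we move the ends of some edges. If the unmoved edges can carry the capacity of every moved end from its old position to its new one, with total congestion $\kappa$, then the two networks are $(1+\kappa)$-equivalent.*

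*Proof.* For (1), the extensions to the different $N_i$ are chosen independently. For (2), glue the trees of the blocks at the cut vertices. Conversely, a placement of a block extends to the whole network at no cost. For (3), moving each tree onto its terminal saves at least as much as it costs. For (4), route each edge along its forest path, whose edges have no smaller capacity. Item (5) follows from the triangle inequality. ∎

### 3.2 Splitting a Network at Its Boundary

**Lemma 3.2.** *Let $B$ be a set of $b$ vertices meeting every component of a network $P$. There is a partition of $V(P)$ into connected sets $V_a\ni a$, for $a\in B$, with the following property. Contract each $V_a$ to $a$, merge parallel edges, and let $F$ be a maximum spanning forest of the result. Then $P$ is $b^3$-equivalent on $V(P)$ to $F\cup\bigcup_a P[V_a]$.*

*Proof.* Take a partition separating $B$ with the least total capacity between parts. If a part has a component without its terminal, move that component to an adjacent part. This does not increase the capacity and reduces the number of cut edges, so we may assume that all parts are connected.

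Let $S\subseteq V_a\setminus\{a\}$. Moving $S$ to another part gives no improvement, so
$$\operatorname{cap}(S,V(P)\setminus V_a)\le(b-1)\operatorname{cap}(S,V_a\setminus S).$$
By the max-flow min-cut theorem, the ends of the cut edges in $V_a$ can be routed to $a$ inside $P[V_a]$ with congestion $b-1$. Apply Fact 3.1(5), and then Fact 3.1(4). ∎

We call $F$ the *skeleton* of $P$ on $B$. If some components miss $B$, we discard them before taking the skeleton. For bounded $b$, the network $P$ is equivalent on $B$ to its skeleton. In the setting of the lemma, Fact 3.1(2) shows that $P$ is good if and only if all $P[V_a]$ are good. Note also that the ends of a skeleton edge are joined in $P$ by a path with no inner vertex in $B$.

### 3.3 Known Theorems

**Theorem 3.3 ([OS81]).** *In a plane network, a demand between vertices of the outer face is routable if it exceeds the capacity of no cut.*

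**Theorem 3.4 (Steiner Point Removal, [CCL+24]).** *Given a connected planar graph with positive edge lengths and a set of terminals, one can find in polynomial time a minor with exactly one terminal in each branch set and the following property. If each of its edges is given the distance between the two terminals as its length, all terminal distances are preserved within an absolute constant factor.*

Let $\Omega$ be a cyclically ordered set of vertices. A *cross* on $\Omega$ is a pair of disjoint paths from $a$ to $c$ and from $b$ to $d$, where $a,b,c,d$ are distinct and occur in $\Omega$ in this order.

**Theorem 3.5 (Two Paths Theorem, [RS90]; see also [KTW18]).** *If $G$ has no cross on $\Omega$, then $G$ is a union of edge-disjoint subgraphs $G_0,\dots,G_r$ such that:*

- *For $i\ge1$, the set $Z_i$ of vertices that $G_i$ shares with the other subgraphs has size at most $3$.*
- *$G_0$ contains $\Omega$ and every $Z_i$.*
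- *After adding a clique on every $Z_i$, the graph $G_0$ can be drawn in a disc with $\Omega$ on the boundary in order.*

We call $G_1,\dots,G_r$ the *flaps*.

**Theorem 3.6 ([FW13]).** *If a cycle passes through $a,b,c,d$ in this order and there is a cross on these vertices, then there is a $K_4$ minor with $a,b,c,d$ in different branch sets.*

**Theorem 3.7 (see [Lov79, Sey86]).** *Three edges of a simple $3$-connected graph lie on a common cycle, unless they have a common end or form an edge cut.*

We also use the *Tutte decomposition* of a $2$-connected multigraph [Tut66]. It is a tree whose nodes carry *torsos*. Each torso is a cycle, a bundle of parallel edges, or a simple $3$-connected graph. Adjacent torsos share one *virtual edge*, and gluing along the virtual edges and deleting them recovers the graph. The part on either side of a virtual edge, together with that edge, is connected and has no cut vertex.

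## 4 The Peeling Step

**Theorem 4.1 (Peeling).** *If $(N,A)$ and $N-A$ are good, then $N$ is good.*

Taking $A$ to be a single vertex, repeatedly, gives the first part of the next corollary. For the second part, replace each of the networks by a tree and delete the shared vertices.

**Corollary 4.2.** *A network is good if deleting a bounded number of vertices makes it good. A union of edge-disjoint good networks is good if only a bounded number of vertices belong to more than one of them.*

To prove Theorem 4.1 we use the following lemma, whose proof we give afterwards.

**Lemma 4.3.** *Let $F$ be a capacitated tree with vertex weights $\mu\ge0$. There are a set $J$ of edges and a center in each component (cluster) of $F-J$ with the following properties. Let $\mu^+(v)$ be $\mu(v)$ plus the capacity of the edges of $J$ at $v$. For a center $z$, let $d(z)$ be the sum of $\mu^+$ over its cluster.*

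1. *Sending $\mu^+(v)$ from every vertex $v$ to its center has congestion at most $2$.*
2. *There is a flow of congestion at most $6$ in $F$ in which every center $z$ sends $d(z)$ and every vertex $v$ receives at most $3\mu(v)$.*

*Proof of Theorem 4.1.* By Fact 3.1(1), we may assume that $N-A$ is a tree $F$. Apply Lemma 4.3, with $\mu(v)$ the capacity between $v$ and $A$. Move to their centers both ends of every edge of $J$, and the end in $F$ of every edge between $F$ and $A$.

By Fact 3.1(5), the result is $3$-equivalent to $N$. It consists of a network $Q$ on $A$ and the centers, with the clusters hanging from the centers. It suffices to show that $Q$ is good.

The network $Q$ is $\beta$-equivalent on $A$ to a tree $T$, for some constant $\beta$. A center $z$ has weighted degree $d(z)$ in $Q$. Continue the flow of Lemma 4.3(2) along the edges to $A$. The flow of $z$ then ends in a probability distribution $\nu_z$ on $A$. By Fact 2.2, every placement of $V(Q)$ satisfies
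$$W(\varphi):=\sum_z d(z)\sum_a\nu_z(a)\|\varphi(z)-\varphi(a)\|\le18\,\mathcal E_Q(\varphi).$$

Let $m_z$ be a median of $\nu_z$ in $T$, so that each component of $T-m_z$ has mass at most $1/2$. Consider the demand that sends $\sum_z d(z)\nu_z(a)\nu_z(a')$ for each ordered pair $a,a'\in A$. Its energy is at most $2W$, so it has congestion at most $36\beta$ in $T$.

Suppose that an edge of $T$ separates $\nu_z$-mass $p\le1/2$ from $m_z$. Then $z$ contributes $2p(1-p)d(z)\ge p\,d(z)$ to the load of that edge. Hence every placement of $V(T)$ satisfies
$$W'(\varphi):=\sum_z d(z)\sum_a\nu_z(a)\|\varphi(m_z)-\varphi(a)\|\le36\beta\,\mathcal E_T(\varphi).$$

Obtain $T^+$ from $T$ by attaching each center $z$ to $m_z$ with capacity $d(z)$. We claim that $T^+$ is equivalent to $Q$ on $V(Q)$. Given a placement $\varphi$ of $V(Q)$, extend $\varphi|_A$ optimally to $T$. Then
$$\mathcal E_{T^+}(\varphi)\le\mathcal E_T(\varphi)+W(\varphi)+W'(\varphi)\le(\beta+18+36\beta^2)\,\mathcal E_Q(\varphi).$$
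Conversely, given a placement $\varphi$ of $V(T^+)$, let $\psi$ be an optimal extension of $\varphi|_A$ to $Q$. Then
$$\begin{aligned}\mathcal E_Q(\varphi)&\le\mathcal E_Q(\psi)+\sum_z d(z)\|\varphi(z)-\psi(z)\|\\&\le\mathcal E_Q(\psi)+\sum_z d(z)\|\varphi(z)-\varphi(m_z)\|+W'(\varphi)+W(\psi)\le56\beta\,\mathcal E_{T^+}(\varphi).\end{aligned}$$
This proves the claim. ∎

*Proof of Lemma 4.3.* Root $F$ and process it from the leaves upward. Put $g(v)=\mu(v)+\sum_u h(u)$, where $u$ ranges over the children of $v$ and $h$ is defined as follows. If $c(uv)\ge g(u)/2$, let $h(u)=g(u)$. Otherwise, add $uv$ to $J$ and let $h(u)=c(uv)$. The center of a cluster is its top vertex.

In (1), an edge $uv\notin J$ carries $g(u)\le2c(uv)$, as required.

For (2), note that $d(z)\le\frac32g(z)$. We send flow downward. A vertex $v$ that holds at most $3g(v)$ units keeps at most $3\mu(v)$ of them, and passes at most $3h(u)\le6c(uv)$ to each child $u$. If $uv\notin J$, then $u$ holds at most $3g(u)$. If $uv\in J$, then $u$ receives at most $\frac32g(u)$ and adds its own $d(u)$, so it again holds at most $3g(u)$. ∎

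### 4.1 Two Base Cases

Take two copies of a tree and join corresponding vertices by *rungs*. A *double tree* is obtained from such a graph by contracting any set of edges other than rungs. Gluing two double trees along a rung, in either orientation, gives a double tree.

**Lemma 4.4.** *Double trees are $7$-good.*

*Proof.* By Fact 3.1(3), we may assume that no edge is contracted. Give each edge of the underlying tree the smaller capacity of its two copies, and let $\mu(v)$ be the capacity of the rung at $v$. Apply Lemma 4.3.

Form a tree $T$ from both copies of every cluster, the heavier copy of every edge of $J$, and a rung of capacity $d(z)$ at every center $z$.

To route the network in $T$, send each rung through the rung at its center. Send the lighter copy of an edge of $J$ along the heavier copy, changing sides at the two centers. By Lemma 4.3(1), the congestion is at most $3$.

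To route $T$ in the network, run the flow of Lemma 4.3(2) in both copies, and join the two flows through the original rungs. This routes the center rungs, and the other edges of $T$ are routed along themselves. The congestion is at most $7$. ∎

**Lemma 4.5.** *If $N$ is a plane network and $A$ lies on its outer face, then $(N,A)$ is $O(1)$-good.*

*Proof.* By Lemma 3.2, we may assume that $|A|\ge3$. Draw $N$ in a disc whose boundary meets it exactly in $A$, and make it connected by adding edges of capacity zero. The boundary arcs between consecutive terminals lie on distinct faces $p_1,\dots,p_{|A|}$.

In the dual graph inside the disc, use capacities as lengths. The distance $\rho(p_i,p_j)$ is the minimum capacity of a cut separating the two intervals of $A$ determined by $p_i$ and $p_j$.

Apply Theorem 3.4 to the dual with terminals $p_i$, replacing zero lengths by sufficiently small positive ones. Draw the edges of the minor as chords of the disc. They do not cross, since their branch sets are disjoint and connected. Add the chords $p_ip_{i+1}$, with indices taken cyclically.

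The chords divide the disc into faces, and each terminal of $A$ lies in a face of its own. Let $T$ be the tree of these faces, where the edge across the chord $p_ip_j$ has capacity $\rho(p_i,p_j)$. Every demand on $A$ that is routable in $N$ is routable in $T$.

Conversely, let $\Delta$ be routable in $T$. Any $p_i$ and $p_j$ are joined by a path of chords of total length $O(\rho(p_i,p_j))$. Every terminal pair separated by $p_i,p_j$ is separated by one of these chords. So the demand between the two intervals is $O(\rho(p_i,p_j))$.

By planarity, each bond of $N$ splits $A$ into at most two intervals. Every cut is a disjoint union of bonds, so $\Delta$ exceeds no cut by more than a constant factor. Theorem 3.3 completes the proof. ∎

## 5 The Marking Step

From now on, fix $w$. A class is *admissible* if it is closed under subgraphs, contains the one-vertex graph, and has treewidth at most $w$. The classes $\mathcal C_w(Y)$ are admissible.

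**Definition 5.1 (Decomposition).** Let $\tau$ be a tree of maximum degree at most $3$, and assign every edge of $G$ to a node of $\tau$. The *adhesion set* of an edge of $\tau$ consists of the vertices incident with edges assigned to both of its sides. This is a *$(k,\eta)$-decomposition* if all adhesion sets have size at most $k$ and the edges at each node form an $\eta$-good graph.

A class is *$k$-tame* if, for every $\eta$, its members with a $(k,\eta)$-decomposition form a good class.

Every class is $0$-tame. A graph of treewidth at most $w$ has a $(w+1,1)$-decomposition with at most one edge per node. To prove that an admissible class is good, it therefore suffices to pass from $(k-1)$-tame to $k$-tame. We do this twice, using the next theorem each time.

**Theorem 5.2 (Marking).** *Let $\mathcal C$ and $\mathcal L$ be admissible, with $\mathcal C$ being $(k-1)$-tame and $\mathcal L$ good. Let $N$ be a network on a connected graph $G\in\mathcal C$ with a $(k,\eta)$-decomposition. Then either $N$ is good, or there are:*

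- *a partition of $G$ into edge-disjoint regions, each with at most $3k$ vertices in the set $\partial$ of vertices shared between regions;*
- *a non-empty family of marked regions, each region $R$ of which contains a connected subgraph $C_R\notin\mathcal L$, its core, with exactly one vertex in $\partial$;*
- *a set of at most $3k$ pins in each core, including that vertex.*

*Moreover, for any choice of trees $\Theta_R\subseteq C_R$ containing the pins, there is a network $N^\circ$ on $G$ with the following properties.*

1. *Every edge of positive capacity at a non-pin vertex of $C_R$ belongs to $\Theta_R$.*
2. *If $(N^\circ,\partial)$ is good, then $N$ is good. Contracting the trees $\Theta_R$ preserves the energy of placements of $\partial$.*
3. *Choose a vertex $x_R\notin\partial$ in every marked region $R$. If these vertices avoid a set $S$ and lie in at most seven components of $G-S$, then $N^\circ[S]$ is good.*

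*Proof.* **The regions.** For a subtree $\sigma$ of the decomposition tree $\tau$, let $N_\sigma$ be the network formed by its edges. Its *boundary* consists of the vertices that are also incident with other edges. Call $\sigma$ *small* if at most two edges of $\tau$ leave it.

For every small $\sigma$, fix a partition of $N_\sigma$ given by Lemma 3.2 for its boundary. If the boundary is empty, then $N_\sigma$ has no edges or all edges, and we use the trivial partition. Call a small $\sigma$ *bad* if some part induces in $N_\sigma$ a graph outside $\mathcal L$.

If $\sigma$ is small and not bad, then $N_\sigma$ is good by Lemma 3.2. The same holds if $\sigma$ is an inclusion-minimal bad subtree. To see this, delete from $\sigma$ a node incident with a leaving edge, or any node if there is no such edge. The remaining components are small and not bad, so Corollary 4.2 applies to them and the deleted node.

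Mark a maximal family of disjoint minimal bad subtrees. A node outside them is a *fork* if its deletion from $\tau$ leaves three components that each contain a marked subtree. The components left after deleting the marked subtrees and the forks are *links*.

Every edge leaving a link has a marked subtree beyond it, so a link with three leaving edges would contain a fork. Hence links are small. By maximality, they are not bad.

The regions are the subgraphs given by the marked subtrees, the forks and the links. Their networks are good and have at most $3k$ boundary vertices. If one region contains all edges, then $N$ is good. Otherwise some region is marked, and every component of every region meets $\partial$.

**The network $N^\circ$.** Partition every region by Lemma 3.2, using the partitions already fixed. In each marked region, let the core be the graph of a part that lies outside $\mathcal L$.

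Represent each skeleton edge by one edge of the region joining the two parts, and give that edge the capacity of the skeleton edge. The pins of a part are its boundary vertex and the ends of the representative edges in it. In every part, take a tree containing the pins, using $\Theta_R$ in the core $C_R$.

Give the edges of these trees a capacity $\Lambda$ that exceeds the total capacity of the representatives. Give all remaining edges capacity zero. This defines $N^\circ$, and (1) is immediate. In each region, the edges of positive capacity form a forest.

Let $F$ be the union of the skeletons. By Lemma 3.2, $N$ is equivalent to $F$ with the parts hanging from their boundary vertices. The parts are good because the regions are. So $N$ is good if $F$ is. By Fact 3.1(3), $F$ and $N^\circ$ have the same energy on $\partial$, with or without the contractions. This proves (2).

**Smaller adhesion.** Attach every link to an adjacent marked subtree or fork, and call the resulting subtrees *cells*. The cells form a tree $\tau'$ of maximum degree at most $3$. A cell with no marked subtree has degree exactly $3$.

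The edges of positive capacity in a cell form at most four forests, which become disjoint after deleting at most $3k$ vertices. By Corollary 4.2, they form an $\eta'$-good graph, where $\eta'$ depends only on $k$.

Call an edge of $\tau'$ *exceptional* if its adhesion set is contained in $S$. Suppose that there are $q$ such edges. Deleting them leaves $q+1$ subtrees, more than half of which have at most two leaving edges. Such a subtree cannot consist only of cells of degree $3$, so it contains a marked region.

Vertices $x_R$ in different subtrees are separated by $S$. Hence $(q+1)/2<7$, and $q\le12$.

Delete from $N^\circ[S]$ the at most $12k$ vertices of the exceptional adhesion sets. Every other adhesion set has a vertex outside $S$. Thus the remaining edges of positive capacity form a subgraph of $G$ with a $(k-1,\eta')$-decomposition on $\tau'$. This subgraph is good because $\mathcal C$ is $(k-1)$-tame. Corollary 4.2 gives (3). ∎

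## 6 From Cores to Marked Edges

We want to remove a $Y$-rich subgraph from every core while keeping the pins connected and keeping $\partial$ in one block. Section 6.1 provides the tool for this, and Section 6.2 applies it.

### 6.1 Routing Around a Subgraph

For an admissible class $\mathcal L$, define $\mathcal L^+$ as follows. A graph of treewidth at most $w$ belongs to $\mathcal L^+$ if each of its connected subgraphs $Q$ has vertices $s,t$, possibly equal, such that $Q-V(L)\in\mathcal L$ for every $s$–$t$ path $L$ in $Q$. This class is admissible and contains $\mathcal L$. Write $\mathcal L^{(j)}$ for the result of applying the operation $j$ times.

**Lemma 6.1.** *If $\mathcal L$ is good, then so is $\mathcal L^+$.*

*Proof.* Assume that $\mathcal L^+$ is $(k-1)$-tame. Let $N$ be a network on a connected graph $G\in\mathcal L^+$ with a $(k,\eta)$-decomposition. Let $s,t$ be the vertices given by the definition for $Q=G$.

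Apply Theorem 5.2 with $\mathcal C=\mathcal L^+$, and let $\Theta_R$ be a spanning tree of $C_R$. Since $C_R\notin\mathcal L$, every $s$–$t$ path meets every core. Contract the trees $\Theta_R$ in $N^\circ$. Each contracted vertex then lies on every $s$–$t$ path. By Theorem 5.2(2), it suffices to show that each block $K$ of the contracted network is good.

Fix an $s$–$t$ path $L$ in the contracted network. It meets $K$ in a subpath, if at all. Let $S$ be $V(K)$ without the ends of this subpath.

Each vertex of $S$ is avoided by some $s$–$t$ path, because we can reroute inside $K$. So $S$ contains no contracted vertex. Moreover, $L-S$ has at most two components, and they contain all contracted vertices. By Theorem 5.2(3), $N^\circ[S]$ is good. By Corollary 4.2, so is $K$. ∎

**Lemma 6.2.** *Suppose that a graph $G$ of treewidth at most $w$ has $j$ disjoint paths between vertex sets $S_1$ and $S_2$. Every subgraph $Q\notin\mathcal L^{(j)}$ of $G$ contains a subgraph $X\notin\mathcal L$ such that $G-V(X)$ still has $j$ such paths.*

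*Proof.* We first claim that if $Q'\notin\mathcal L^+$ is a connected subgraph of $G$, then any $s,t\in V(Q')$ are joined in $Q'$ by a path $L$ with $Q'-V(L)\notin\mathcal L$.

Suppose not, and fix an $s$–$t$ path $L_0$ in $Q'$. Let $Q''\subseteq Q'$ be connected. If $L_0$ misses $Q''$, then $Q''\in\mathcal L$. Otherwise, let $s',t'$ be the first and last vertices of $L_0$ in $Q''$. Every $s'$–$t'$ path in $Q''$ extends along $L_0$ to an $s$–$t$ path, so deleting it from $Q''$ leaves a member of $\mathcal L$. Thus $Q'\in\mathcal L^+$, a contradiction.

We now use induction on $j$, the case $j=0$ being trivial. Apply the case $j-1$ to the class $\mathcal L^+$ and pass to a component. This gives a connected $Q'\subseteq Q$ outside $\mathcal L^+$, and $j-1$ disjoint paths avoiding it.

View these paths as a flow with unit vertex capacities, and take an augmenting path. If it misses $Q'$, put $X=Q'$. Otherwise, let $s,t$ be its first and last vertices in $Q'$. No flow passes through $Q'$, so we may replace the portion from $s$ to $t$ by the path $L$ of the claim. The augmented flow avoids $X=Q'-V(L)$. ∎

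### 6.2 Proof of Theorem 2.4

Let $G'$ be a multigraph with a set $M$ of *marked edges*. Subdivide each marked edge by a *midpoint*. A set $S\subseteq V(G')$ is *remote* if, after deleting $S$, the midpoints lie in at most six components. We prove the following theorem in Section 7.

**Theorem 6.3.** *Let $G'$ be a connected multigraph with no cut vertex. Let $e$ be one of its edges, and let $M$ be a non-empty set of marked edges other than $e$. Let $N'$ be a network on $G'-e-M$ such that $N'[S]$ is good for every remote $S$. Then $N'$ is good in each of the following cases:*

1. *No cycle contains $e$ and two marked edges.*
2. *No bond contains $e$ and two marked edges.*

*Proof of Theorem 2.4.* Put $\mathcal L=\mathcal C_w(Y)$ and $\mathcal C=\mathcal C_w(Y')$, and assume that $\mathcal C$ is $(k-1)$-tame. Let $N$ be a network on $G\in\mathcal C$ with a $(k,\eta)$-decomposition. By Fact 3.1(2), we may assume that $G$ is $2$-connected. Since $G$ is not $Y'$-rich, there are distinct vertices $s,t$ between which it does not contain $Y'$.

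Let $p=3k+2+2\cdot3^{3k+2}$. The class $\mathcal L^{(p)}$ is good by Lemma 6.1, so we can apply Theorem 5.2 with it in place of $\mathcal L$. Put $B=\partial\cup\{s,t\}$.

**Choosing the rich subgraphs.** Let $R$ be a marked region, and put $B_R=B\cap V(R)$ and $I_R=V(R)\setminus B$. Starting from $C_R$, apply Lemma 6.2 repeatedly to obtain a subgraph $X_R\subseteq C_R$ outside $\mathcal L$ such that:

- (a) $X_R$ avoids $s$, $t$ and the pins, and the pins lie in one component of $C_R-V(X_R)$.
- (b) Let $B_1,B_2\subseteq B_R$ be disjoint and let $j\le2$. If $G[I_R]$ has $j$ disjoint paths from neighbors of $B_1$ to neighbors of $B_2$, then so does $G[I_R]-V(X_R)$.

Condition (a) asks for at most $3k+2$ single paths, since avoiding a vertex means preserving a one-vertex path. Once (a) holds, the current subgraph lies in $G[I_R]$. Condition (b) concerns at most $3^{3k+2}$ pairs $B_1,B_2$. Shrinking the subgraph preserves earlier requirements, so $p$ levels suffice.

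Shrink $X_R$ once more so that it is $Y$-rich. By (a), we can choose $\Theta_R$ disjoint from $X_R$. By Theorem 5.2(1), all edges at vertices of $X_R$ have capacity zero in $N^\circ$.

**The set $B$ stays in one block.** Delete the sets $V(X_R)$ one at a time. We claim that the following property is preserved: for every $v\in V(G)$, the set $B\setminus\{v\}$ lies in one component of the current graph minus $v$. It holds initially because $G$ is $2$-connected.

Suppose that it first fails for $v$ when $X_R$ is deleted. Partition the remaining vertices other than $v$ into sets $V_1,V_2$ that both meet $B$ and have no edge between them. Put $B_i=B_R\cap V_i$. Call a path in $G[I_R]$ from a neighbor of $B_1$ to a neighbor of $B_2$ a *connector*. Every connector that avoids $X_R$ contains $v$.

If $v\notin I_R$, then (b) shows that there are no connectors, and we put $v'=v$. If $v\in I_R$, then (b) shows that there are no two disjoint connectors. By Menger's theorem, some $v'\in I_R$ meets all of them.

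Now consider the graph just before the deletion of $X_R$. Take a path in it from $B\cap V_1$ to $B\cap V_2$ that avoids $v'$. Its vertices outside $I_R$ lie in $V_1\cup V_2$, so it can change sides only along a connector. This is impossible, and the claim follows.

Let $G_0$ be the graph left after all deletions, and add a new edge $e=st$. By the claim, the block $G_1$ of $G_0+e$ containing $e$ contains $B$. Put $N'=N^\circ[V(G_1)]$. The networks $N'$ and $N^\circ$ have the same energy on $\partial$. By Theorem 5.2(2), it suffices to show that $N'$ is good.

**The marked edges.** Since $G$ is $2$-connected, each $X_R$ has two disjoint paths to $V(G_1)$. Take them minimal. They stay in $R$, because $\partial\subseteq V(G_1)$. Add to $G_1$ a marked edge joining their ends, and call the resulting multigraph $G'$.

Each marked edge stands for a subgraph of $G$ that contains $Y$ between the ends of that edge, in either order. These subgraphs meet $G_1$ and one another only at their ends.

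A cycle through $e$ and two marked edges would give the series doubling of $Y$ between $s$ and $t$ in $G$. A bond through them would give the parallel doubling, by contracting its two sides. By the choice of $s,t$, one of the two cases of Theorem 6.3 holds.

Finally, let $S$ be remote, and choose $x_R\in V(X_R)$. Deleting $e$ adds at most one component, so the vertices $x_R$ lie in at most seven components of $G-S$. By Theorem 5.2(3), $N'[S]=N^\circ[S]$ is good. Theorem 6.3 now shows that $N'$ is good. Hence $\mathcal C$ is $k$-tame. ∎

## 7 Cycles and Bonds Through Marked Edges

This section proves Theorem 6.3. We may assume that $G'$ has at least three vertices. Root its Tutte decomposition at the torso containing $e$, and call a node *active* if its subtree contains a marked edge. The *ports* of an active node $x$ are the following edges of its torso:

- the *parent port*, which is the virtual edge to its parent, or $e$ at the root;
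- the marked edges;
- the virtual edges to active children.

The ends of the ports are *port vertices*. The *far side* of a port is the part of $G'$ that it stands for, or the port itself if it is not virtual. It contains a path between the ends of the port that passes through $e$, for the parent port, or through a marked edge, for any other port.

Replacing virtual edges by paths in this way gives a subdivision of the torso inside $G'$. So a cycle or bond through several ports of a torso gives a cycle or bond of $G'$ through corresponding edges of $M\cup\{e\}$.

Let $P_x$ be the part of $N'$ in the torso of $x$ and in the subtrees of its inactive children, including all port vertices of $x$. The networks $P_x$ partition the edges of $N'$ and share only port vertices.

We use one observation repeatedly. Since $G'$ is connected, a set that contains no end of a marked edge and has at most six neighbors is remote. In particular:

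$(\ast)$ If $x$ has at most three ports, then $P_x$ without its port vertices is good.

Suppose that $x$ has exactly two ports, $uv$ and $u'v'$, and that they are disjoint. The skeleton of $P_x$ on these four vertices is a forest, so it omits one of the four possible edges between the ports. We name the vertices so that it omits $vu'$. Then:

$(\ast\ast)$ The skeleton is contained in the cycle $uu'v'v$ together with the chord $uv'$.

### 7.1 No Cycle Through Two Marked Edges

We claim that every active node $x$ has one of three types:

1. All ports have a common end.
2. There are exactly three ports, and they form an edge cut of the torso.
3. There are exactly two ports, and they are disjoint.

This is clear if there are only two ports, or if the torso is a bundle. Otherwise the torso cannot be a cycle, so it is $3$-connected. By Theorem 3.7, the parent port $f_0$ and any two other ports have a common end or form a cut.

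If they always have a common end, then $x$ has type 1, since the torso is simple. So suppose that $\{f_0,f,g\}$ is a cut with no common end, and that there is a fourth port $h$. Then $\{f_0,f,h\}$ is not a cut, because the symmetric difference $\{g,h\}$ would be one. Likewise, $\{f_0,g,h\}$ is not a cut. Thus both $f$ and $g$ contain the common end of $f_0$ and $h$, a contradiction. This proves the claim.

Next we show that $P_x$ is equivalent, on its port vertices, to a network on a double tree in which the ends of every port are joined by a rung.

- **Type 1.** Let $a$ be the common end. In the far side of a port $av$, every midpoint has a path to $a$ that avoids $v$. So $V(P_x)\setminus\{a\}$ is remote, and $P_x-a$ is good. Replace $P_x-a$ by a tree. A tree with one additional vertex lies in a double tree with one copy contracted to a point.
- **Type 2.** The network $P_x$ is a disjoint union of two networks, each containing one end of every port. Replace each by its skeleton on these ends. Each skeleton lies in a contraction of a star whose three leaves are those ends. The two stars give the double tree.
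- **Type 3.** The graph in $(\ast\ast)$ is a contraction of a ladder with three rungs, whose outer rungs are the ports.

Let $A$ be the set of all port vertices. Glue the double trees along the ports. By Fact 3.1(1) and Lemma 4.4, $(N',A)$ is good.

The network $N'-A$ is the disjoint union of the networks $P_x-A$. For types 2 and 3, these are good by $(\ast)$. For type 1, the set $V(P_x)\setminus A$ is remote, because all far sides are connected and contain $a$. So $N'-A$ is good, and Theorem 4.1 proves Case (1) of Theorem 6.3. ∎

### 7.2 No Bond Through Two Marked Edges

Edges of a connected graph lie in a common bond exactly when they all join the same two disjoint connected subgraphs. For three edges, this means that they lie on the three different paths of a *theta*, which is a union of three internally disjoint paths between two vertices.

For a subgraph $K$, an *ear* is a path that meets $K$ exactly in its two distinct ends. In a $2$-connected graph, every edge outside $K$ lies on an ear, provided that $K$ has at least two vertices.

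We need the following lemma, which we prove at the end of the section.

**Lemma 7.1.** *Let $\Pi$ be a set of at least three edges of a simple $3$-connected graph, no three of which lie in a bond. Then some cycle contains $\Pi$, and there is no cross on the ends of the edges of $\Pi$, ordered along this cycle.*

*Proof of Case (2) of Theorem 6.3.* We first show that no bond contains three marked edges. Suppose that they lie on the three paths of a theta. If $e$ is on the theta, then $e$ and two of them lie in a bond. Otherwise, take an ear through $e$, with ends $p,q$.

If $p,q$ lie on the same path of the theta, reroute that path through $e$, which returns us to the previous case. If not, they are inner vertices of, say, the first and second paths. Cut the first and third paths at their marked edges. Cut the second next to $q$, on the side that separates $q$ from $p$. This again gives a bond through $e$ and two marked edges, a contradiction.

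Consequently, no bond of a torso contains three ports. For every active $x$, we now construct a connected plane graph $\Gamma_x$, on a subset of $V(P_x)$, that has the ports on its outer face. Writing $A_x$ for the vertex set of that face, we ensure that:

- (a) $P_x$ is equivalent on $A_x$ to a network on $\Gamma_x$.
- (b) $P_x-A_x$ is good.

If $x$ has two ports, let $\Gamma_x$ consist of the ports and the skeleton of $P_x$ on the port vertices. It can be drawn with all vertices and both ports on the outer face. For four vertices this follows from $(\ast\ast)$, and for fewer it is clear. Property (a) follows from Lemma 3.2, and (b) from $(\ast)$.

Suppose that $x$ has at least three ports. Its torso is not a bundle, so it is a cycle or is $3$-connected. In either case there is a cyclic order of the port vertices, with the ends of each port consecutive, on which the torso has no cross. For a $3$-connected torso this is Lemma 7.1. Then $P_x$ has no cross either, since a path through an inactive child can be replaced by its virtual edge.

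Apply Theorem 3.5 to $P_x$. Replace each flap $G_i$ by the following edges on $Z_i$: join two vertices whenever $G_i$ has a path between them with no inner vertex in $Z_i$. Draw the ports along the boundary of the disc. This gives $\Gamma_x$, which is connected because $P_x$ together with the ports is. It contains the skeleton of every flap, so (a) holds.

Call a flap *outer* if $|Z_i\cap A_x|\ge2$. Obtain $S$ from $V(P_x)$ by removing $A_x$ and the sets $V(G_i)\setminus Z_i$ of the outer flaps.

The boundary of the outer face of $\Gamma_x$ is connected. Each of its edges is a port, an edge of $P_x$, or an edge realized by a path through an outer flap that avoids $S$. Hence all far sides lie in one component of $G'-S$. So $S$ is remote, and $N'[S]$ is good.

For an outer flap, $V(G_i)\setminus Z_i$ has at most three neighbors and is remote. The network $G_i-A_x$ has at most one further vertex, so it is good by Corollary 4.2. Now $P_x-A_x$ consists of $N'[S]$ and these networks, each attached at no more than one vertex. Fact 3.1(2) gives (b).

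Finally, glue the graphs $\Gamma_x$ along the virtual edges, drawing each child in the outer face of its parent. Every port is used at most once, so $A=\bigcup_x A_x$ lies on the outer face of the result. By (a) and Lemma 4.5, $(N',A)$ is good. The network $N'-A$ is the disjoint union of the networks $P_x-A_x$, and is good by (b). Theorem 4.1 completes the proof. ∎

*Proof of Lemma 7.1.* Take a cycle with as many edges of $\Pi$ as possible. If it misses some $g\in\Pi$, take an ear through $g$. One of the two arcs between the ends of the ear has no edge of $\Pi$, since otherwise three such edges lie in a bond. Replacing that arc by the ear improves the cycle. So the cycle contains $\Pi$.

**Step 1: no subdivision of $K_4$ has edges $f,f'\in\Pi$ on opposite segments.** Suppose that $K$ is such a subdivision, with branch vertices $a,b,c,d$. Let $f$ lie on the segment $ab$ and $f'$ on the segment $cd$. Call the other four segments *sides*. Call the four paths left from $ab$ and $cd$ after deleting $f,f'$ *corners*.

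Delete $f$, $f'$ and one edge from each of two opposite sides. This splits $K$ into two connected parts, joined by all four deleted edges. So a third edge $g\in\Pi$ cannot lie on a side.

These splits separate any two vertices of $K$ that are not in the same corner. Indeed, one of the two choices of opposite sides separates any two given corners, and an inner vertex of a side can be put in either part.

If $g$ is outside $K$, an ear through $g$ must therefore have both ends in one corner, and we can reroute that corner through $g$. By symmetry, we may assume that $f$ and $g$ both lie on $ab$. Subject to this, choose $K$ with $ab$ as short as possible.

By $3$-connectivity, there is an ear from an inner vertex $x$ of $ab$ to a vertex $p$ of $K$ outside $ab$. By symmetry, assume that $f$ lies between $x$ and $b$, and that $p$ lies on $ac$, on $bc$, or in the corner of $c$. Add the ear to $K$.

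- If $p$ lies on $ac$, remove the edges and inner vertices of $ac$ between $a$ and $p$.
- Otherwise, remove the edges and inner vertices of $ac$, and let $p$ replace $c$ as a branch vertex.

In both cases we obtain a subdivision of $K_4$ in which $x$ replaces $a$. The edge $f$ lies on the shorter segment $xb$, opposite to $f'$, and the path from $x$ through $a$ to $d$ is a side. By minimality, $g$ is not on $xb$. So it lies on this side, a contradiction.

**Step 2: there is no cross.** Suppose that there is one. By Theorem 3.6, there is a $K_4$ minor in which every branch set contains an end of an edge of $\Pi$. Extend the branch sets to a partition of the vertices. We modify them so that an edge of $\Pi$ leaves each one.

Suppose that no edge of $\Pi$ leaves the branch set $U$. Then $U$ contains both ends of such an edge. By $2$-connectivity, $U$ has two vertices that have neighbors outside $U$ and are not cut vertices of the subgraph induced by $U$. (If that subgraph has a cut vertex, take one from each of two end-blocks.)

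One of these two vertices, say $v$, is the only neighbor in $U$ of at most one of the other three branch sets. Move $v$ to that branch set, or to any adjacent one if there is none.

We still have a $K_4$ minor, and $U$ still contains an end of an edge of $\Pi$. Every edge of $\Pi$ that joined two branch sets still does. Repeating this move achieves our aim.

The pairs of branch sets joined by edges of $\Pi$ now cover all four vertices of $K_4$. So they include three edges at one vertex, or two opposite edges. The first case gives a bond with three edges of $\Pi$. In the second case, since $K_4$ has maximum degree $3$, the minor contains a subdivision forbidden by Step 1. ∎

## Appendix A: Omitted Proofs

*Proof of the running time in Theorem 1.1.* Read each proof that a class is good, or $k$-tame, as a procedure that returns a tree. Within a class, the procedure for adhesion $k$ calls the one for adhesion $k-1$. In addition, the procedure for $\mathcal C_w(Y')$ calls the one for $\mathcal C_w(Y)^{(p)}$, and the procedure for $\mathcal L^+$ calls the one for $\mathcal L$.

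The recursion depth thus depends only on $H$. Each call makes polynomially many further calls, all on subgraphs of its input. The graphs at decomposition nodes become forests after deleting a bounded number of known vertices, so Corollary 4.2 handles them directly.

It remains to consider the work inside one call. All graphs on which we search have bounded treewidth. Membership in $\mathcal C_w(Y)$ is expressible in monadic second-order logic with quantification over vertex and edge sets, and the operation $\mathcal L\mapsto\mathcal L^+$ preserves this. The requirements on $s$, $t$ and $X_R$ are expressible in the same logic. Hence these classes can be recognized, and these objects found, in polynomial time [ALS91].

There are polynomially many small subtrees, since each is determined by at most two leaving edges and a choice of side. The partition in Lemma 3.2 is a minimum multiway cut for a bounded number of terminals, which dynamic programming finds in polynomial time. The Tutte decomposition and the structures in Theorems 3.4 and 3.5 can be computed in polynomial time. The cycle in Lemma 7.1 is found by the exchange in its proof. The constructions in Theorem 4.1 and Lemmas 4.3 and 4.4 are explicit.

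After each call, remove non-terminal leaves and suppress non-terminal nodes of degree two. This preserves the energy and leaves a tree of linear size. All numbers have polynomial bit length, so the total running time is polynomial for fixed $H$. ∎
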